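\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{A strong halfspace theorem for ancient mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two disjoint connected ancient mean curvature flows in $\R^{n+1}$ are either separated by a fixed hyperplane, or come within distance $C|t|^{-1/2}$ of each other as $t\to-\infty$. The rate is sharp in every dimension, and no bound on curvature, area or entropy is assumed. We give applications to translating solitons, minimal hypersurfaces, mean convex regions and entire graphs.
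\end{abstract}

\maketitle

\section{Introduction}
By the strong halfspace theorem of Hoffman and Meeks~\cite{HM90}, two disjoint connected properly immersed minimal surfaces in $\R^3$ are parallel planes. Their method places a stable minimal hypersurface between the two given ones. Together with the stable Bernstein theorems~\cite{CL24,CLMS24,Maz24,HLW26}, it still yields a separating hyperplane up to $\R^7$. From $\R^8$ on there need not be such a hyperplane~\cite{BDG69,HS85}. For ancient mean curvature flows, the parabolic counterpart of complete minimal hypersurfaces, separation fails already in $\R^2$, as two concentric circles show. In this paper we determine what survives: two disjoint ancient flows can fail to be separated only if they were very close in the past.

\begin{theorem}\label{thm-smooth}
Let $M_t$ and $N_t$, $t<0$, be mean curvature flows of connected properly immersed hypersurfaces in $\R^{n+1}$, $n\ge1$, with $M_t\cap N_t=\emptyset$ for all $t$. Then at least one of the following holds.
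\begin{enumerate}[(i)]
\item There is a hyperplane, independent of $t$, that separates $M_t$ from $N_t$ for all $t$.
\item There is a constant $C$ such that, for all sufficiently negative $t$,
\[
\dist\big(M_t\cap B_{R(t)},\,N_t\cap B_{R(t)}\big)\le C|t|^{-1/2},
\qquad R(t):=\sqrt{|t|\log|t|}.
\]
\end{enumerate}
\end{theorem}

The rate $|t|^{-1/2}$ is optimal for every $n$. The theorem is also a Frankel property~\cite{Fra66}: two ancient flows satisfying neither (i) nor (ii) must intersect.

\begin{remark}
Chini and M\o ller classified the convex hull of the set swept out by a single translator~\cite{CM21} or ancient flow~\cite{CM19}. For pairs of flows, the Frankel property is known for self-shrinkers~\cite{IPR21,CCMS24}. The avoidance principles of Ilmanen (\cite{Ilm96}, see also the appendices of~\cite{CCMS24}), White~\cite{Whi24} and Colding--Minicozzi~\cite{CM26} limit how much the distance between two flows can decrease. Theorem~\ref{thm-smooth} says that the distance must increase at a definite rate unless a hyperplane lies in between. We know of no earlier result of this kind for general ancient flows.
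\end{remark}

The proof applies to singular flows as well, so we fix the following terminology.

\begin{definition}\label{notation}
We write $B_r(p)$ for a closed ball and $B_r=B_r(0)$. The distance to an empty set is $+\infty$. A hyperplane \emph{separates} two sets if they lie in opposite closed halfspaces. A smooth flow $F$ is \emph{properly immersed} if $(p,t)\mapsto(F(p,t),t)$ is proper over compact time intervals.

Let $I$ be an interval. A closed subset $X$ of $\R^{n+1}\times I$, with time slices $X_t$, is a \emph{weak set flow} if the following holds. Whenever $\phi$ is smooth and its restriction to $X\cap\{t\le t_0\}$ has a local minimum at $(x_0,t_0)$, with $t_0>\inf I$, there is a unit vector $\nu$ such that at this point
\begin{equation}\label{wsf}
D\phi\in\R\nu,\qquad \phi_t\le\Delta\phi-D^2\phi(\nu,\nu).
\end{equation}
This is the viscosity form of the usual notion; see~\cite{AS96,HW23}. For two weak set flows $X,Y$ we put
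\[
d_R(t)=\dist(X_t\cap B_R,\,Y_t\cap B_R).
\]
\end{definition}

\begin{theorem}\label{thm-weak}
The conclusion of Theorem~\ref{thm-smooth} holds for disjoint weak set flows $X,Y$ on $(-\infty,0)$, provided that each slice $X_t$, $Y_t$ is nonempty and any two of its points are joined in it by a Lipschitz curve.
\end{theorem}

Flows that keep a positive distance are separated by a slab, of the largest possible width:

\begin{theorem}\label{thm-slab}
For $M_t$ and $N_t$ as in Theorem~\ref{thm-smooth},
\[
\inf_{t<0}\dist(M_t,N_t)=\dist\Big(\conv\bigcup_{t<0}M_t,\ \conv\bigcup_{t<0}N_t\Big).
\]
\end{theorem}

Translating and static flows give strong halfspace theorems for elliptic problems, in all dimensions. Mean convex regions with disconnected boundary are discussed by Gromov in~\cite[Section 3]{Gro19}.

\begin{theorem}\label{thm-translator}
Let $\Sigma_1,\Sigma_2\subset\R^{n+1}$ be disjoint connected properly immersed translating solitons with velocity $e_{n+1}$. Then either a hyperplane parallel to $e_{n+1}$ separates them, or for some $C$ and all sufficiently large $h$,
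\[
\dist(\Sigma_1\cap B,\Sigma_2\cap B)\le Ch^{-1/2},\qquad B=B_{\sqrt{h\log h}}(he_{n+1}).
\]
\end{theorem}

\begin{theorem}\label{thm-static}
Let $\Sigma_1,\Sigma_2\subset\R^{n+1}$ be either disjoint connected properly immersed minimal hypersurfaces, or two boundary components of a connected mean convex open set with smooth properly embedded boundary. Then either a hyperplane separates them, or for some $C$ and all sufficiently large $R$,
\[
\dist(\Sigma_1\cap B_R,\Sigma_2\cap B_R)\le CR^{-1}\sqrt{\log R}.
\]
\end{theorem}

We also obtain a parabolic counterpart of the Bernstein theorem of Ecker and Huisken~\cite{EH90} for minimal graphs whose slope grows sublinearly. For ancient graphs of bounded slope, see~\cite{EH91,Kun16}.

\begin{theorem}\label{thm-graph}
Let $M_t$, $t<0$, be a smooth mean curvature flow of graphs of functions $f(\cdot,t):\R^n\to\R$. If
\[
\liminf_{t\to-\infty}\ |t|^{-1/2}\sup_{M_t\cap B_{2R(t)}}|Df|=0,
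\]
then $M_t$ is a static hyperplane.
\end{theorem}

The following examples show in what sense these results are optimal.

\begin{example}
The concentric spheres of radii $\sqrt{-2nt}$ and $\sqrt{2n(1-t)}$ are not separated by a hyperplane, and their distance is asymptotic to $\sqrt{n/2}\,|t|^{-1/2}$. So the rate in Theorem~\ref{thm-smooth} is sharp for every $n$. The radius $R(t)$ cannot be replaced by $o(|t|^{1/2})$; we do not know whether its logarithmic factor is needed.
\end{example}

\begin{example}
For $n\ge2$ the bowl soliton is the graph of a radial function $b$ with $b\sim|x|^2/(2n-2)$ and $|Db|\sim|x|/(n-1)$~\cite{CSS07}. At height $h$ its slope is of order $h^{1/2}$, so its distance there from a vertical translate is of order $h^{-1/2}$. Hence the rate in Theorem~\ref{thm-translator} is sharp, and in Theorem~\ref{thm-graph} a finite lower limit would not suffice.
\end{example}

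\begin{example}
Let $n+1\ge8$ be even. The Hardt--Simon leaves on the two sides of the Simons cone are disjoint minimal hypersurfaces that no hyperplane separates. By~\cite{HS85}, their distance in $B_R$ is of order $R^{-\gamma_n}$, where
\[
\gamma_n=\tfrac{n-2}{2}-\sqrt{\tfrac{(n-2)^2}{4}-(n-1)}\longrightarrow1\qquad(n\to\infty).
\]
So the power $R^{-1}$ in Theorem~\ref{thm-static} is the best one valid in all dimensions. We do not claim that it is optimal for a fixed $n$.
\end{example}

\begin{example}
Two grim reapers in disjoint parallel strips show that (i) does not imply flatness. Connectedness cannot be dropped: take for $M_t$ a pair of static parallel hyperplanes, and for $N_t$ a third one between them.
\end{example}

\subsection*{Ideas of the proof}
Suppose that at time $0$ two flows are at distance $d$ in a large ball. In place of the stable hypersurface of~\cite{HM90}, we put between them the level sets of a function $u$ whose stretched graph $\{x_{n+2}=u/\eps\}$ moves by mean curvature. This is the regularization of Evans and Spruck~\cite{ES91}. A grim reaper barrier keeps the values of $u$ on the two flows about $d$ apart. As in Ilmanen's localized avoidance principle, we work with a conformal metric $\eta^{-2}|dx|^2$, where $\eta$ vanishes on a shrinking sphere. The Lipschitz constant of $u$ in this metric is controlled by the initial data alone.

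Next we show that at time $T$ the second fundamental form of the graph satisfies $|A||Du|\lesssim T^{-1/2}$. For entire graphs of bounded slope this goes back to Ecker and Huisken~\cite{EH89}. The main difficulty is to localize it, because their interior estimate~\cite{EH91} loses a power of the slope $1/\eps$. We compare $|A|$ with a slightly concave function of the vertical component of the normal, and lose only $\sqrt{\log(1/\eps)}$. The barrier lets us take $\eps=d^2/(100T)$, so a ball of radius $\sqrt{T\log T}$ absorbs this loss.

Finally we fix a curve in each flow at time $T$ and join the two curves by a ruled surface. If $d\gg T^{-1/2}$, the coarea formula gives a level curve of $u$ on this surface along which the direction of $Du$ is almost constant. That direction almost separates the two curves. Only the fixed ruled surface is ever integrated over, which is why no area bound is needed.

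\section{Properties of weak and graphical flows}

We first check that the objects in the introduction are weak set flows.

\begin{lemma}\label{examples-lemma}
The spacetime track of a properly immersed mean curvature flow is a weak set flow. So is $Z\times I$, where $Z$ is a closed smooth domain whose boundary has mean curvature vector pointing weakly out of $Z$.
\end{lemma}

\begin{proof}
Both sets are closed. Let $\phi$ be as in Definition~\ref{notation}. In the first case let $\nu$ be the normal of a sheet through $(x_0,t_0)$. Then $D\phi\in\R\nu$, and along this sheet
\[
0\ge\big(\tfrac{d}{dt}-\Delta_{M_t}\big)\phi=\phi_t-\Delta\phi+D^2\phi(\nu,\nu).
\]
In the second case $\phi_t\le0$. If $x_0$ is interior to $Z$, then $D\phi=0$ and $D^2\phi\ge0$, so any $\nu$ works. If $x_0\in\partial Z$, let $\nu$ be the outward normal and $H\nu$, $H\ge0$, the mean curvature vector. Then $D\phi=-|D\phi|\nu$ and
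\[
0\le\Delta_{\partial Z}\phi=\Delta\phi-D^2\phi(\nu,\nu)-H|D\phi|,
\]
which gives \eqref{wsf}.
\end{proof}

\begin{lemma}\label{halfspace-lemma}
If a slice $X_{t_0}$ of a weak set flow lies in $\{x\cdot e\le c\}$, then so do all later slices.
\end{lemma}

\begin{proof}
Fix $t_1>t_0$ and $\theta>0$, and let $\phi=c-x\cdot e+\theta\big(|x|^2+(2n+1)(t-t_0)\big)$. If $\phi$ were negative somewhere on $X\cap\{t_0\le t\le t_1\}$, it would attain its minimum on this set, at a time greater than $t_0$. Then \eqref{wsf} would give $(2n+1)\theta\le2n\theta$. So $\phi\ge0$ there, and we let $\theta\to0$.
\end{proof}

For $\eps>0$ and a function $u(x,t)$, $x\in\R^{n+1}$, write $W=\sqrt{\eps^2+|Du|^2}$ and consider
\begin{equation}\label{graph-eq}
u_t=Qu:=\Delta u-W^{-2}D^2u(Du,Du).
\end{equation}
By a solution on $B_r\times[0,T]$ we mean one that is smooth for $|x|<r$, $t>0$, with $u,u_t,Du,D^2u$ continuous on the closed cylinder. If $u$ is a solution, so is $h-u$ for any constant $h$.

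Equation \eqref{graph-eq} says that the graphs $\Gamma_t=\{(x,u(x,t)/\eps)\}\subset\R^{n+2}$ move by mean curvature. Their unit normal is $(-Du/W,\,w)$, where $w=\eps/W$. Let $A$ be their second fundamental form, $\nabla$ their covariant derivative, and $\Box=\frac{d}{dt}-\Delta_{\Gamma_t}$, with the time derivative taken along the normal motion. We use the standard evolution equations~\cite{Hui84,EH89}
\begin{equation}\label{evolution}
\Box w=|A|^2w,\qquad \Box|A|^2=-2|\nabla A|^2+2|A|^4,\qquad \Box|x|^2=-2(n+w^2).
\end{equation}
Here $x$ denotes the first $n+1$ coordinates, so that $\big|\nabla|x|^2\big|\le2|x|$.

\begin{lemma}\label{dirichlet}
Let $g$ be smooth on $B_r\times[0,T]$, with $g_t=Qg$ at $t=0$. Then \eqref{graph-eq} has a solution equal to $g$ on the parabolic boundary.
\end{lemma}

\begin{proof}
We use the following classical result \cite[Chapter VI, \S4]{LSU68}. Let $a^{ij}(p)$ be smooth, positive definite, and constant outside a compact set. Then the Dirichlet problem for $u_t=a^{ij}(Du)u_{ij}$ on $B_r\times[0,T]$, with smooth data satisfying the equation on $\partial B_r\times\{0\}$, has a solution with the regularity described above.

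Apply this to $a(p)=\mathrm{Id}-\chi(p)\,p\otimes p/(\eps^2+|p|^2)$, where $0\le\chi\le1$ has compact support and equals $1$ on the range of $Dg$. We have $0<a\le\mathrm{Id}$ and $\tr a\ge n$. Hence there is $K$, depending on $g$ but not on $\chi$, such that $g+K(r^2-|x|^2)$ is a strict supersolution and $g-K(r^2-|x|^2)$ is a strict subsolution. It follows that $|Du|\le\sup|Dg|+2Kr$ on the parabolic boundary. Each directional derivative of $u$ solves a linear parabolic equation without zeroth order term, so the same bound holds everywhere. It remains to take $\chi=1$ on the ball of that radius.
\end{proof}

\section{Main estimate}
Throughout this section $X$ and $Y$ are weak set flows on $[0,T]$, and $C$ depends only on $n$.

\subsection{Construction of a separating function}
The first lemma bounds how far the values of $u$ can drift along a weak set flow. Doubling of variables was used by Deckelnick~\cite{Dec00} to estimate the error in the regularization \eqref{graph-eq}. Here we take a grim reaper as the penalty function.

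\begin{lemma}\label{barrier}
Let $u$ solve \eqref{graph-eq} on $B_r\times[0,T]$, and let $\rho>0$. Suppose $u(x,t)\le0$ at every point of the parabolic boundary with $\dist(x,X_t)\le\rho$. Then
\[
u\le\frac{\pi\eps T}{2\rho}\qquad\text{on }X\cap(B_r\times[0,T]).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\pi\eps/(2\rho)$ and $\psi(s)=-\frac{\eps^2}{\sigma}\log\cos\frac{\sigma s}{\eps}$ for $|s|<\rho$. The function $\psi$ is even and nonnegative, vanishes at $0$, tends to $+\infty$ as $|s|\to\rho$, and satisfies
\[
\eps^2\psi''=\sigma\big(\eps^2+(\psi')^2\big).
\]
Fix $\sigma'>\sigma$. We claim that
\[
u(x,t)-\psi(|x-y|)-\sigma't\le0\qquad\text{whenever }x\in B_r,\ (y,t)\in X,\ |x-y|<\rho.
\]
The lemma follows by taking $x=y$ and letting $\sigma'\to\sigma$.

If the claim fails, the left side attains a positive maximum at some $(x_0,y_0,t_0)$. Since $u(x_0,t_0)>0$, we have $|x_0|<r$ and $t_0>0$. Put $z=x_0-y_0$. The function $\phi(y,t)=\sigma't-u(y+z,t)$ has a local minimum on $X$ at $(y_0,t_0)$. So there is a unit vector $\nu$ such that, at $(x_0,t_0)$, we have $Du\in\R\nu$ and
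\[
\sigma'\le u_t-\Delta u+D^2u(\nu,\nu)=\frac{\eps^2}{\eps^2+|Du|^2}\,D^2u(\nu,\nu).
\]
Now vary $x$ alone. If $z\ne0$, then $Du=\psi'(|z|)z/|z|\neq0$, so $\nu=\pm z/|z|$ and $D^2u(\nu,\nu)\le\psi''(|z|)$. If $z=0$, then $Du=0$ and $D^2u\le\psi''(0)\,\mathrm{Id}$. In both cases we get $\sigma'\le\sigma$, a contradiction.
\end{proof}

\begin{lemma}\label{separating}
Let $r,\rho,h>0$ with $8(n+1)T\le r^2$. Let
\[
K_X=\{(x,t)\in B_r\times[0,T]:\dist(x,X_t)\le\rho\},
\]
and define $K_Y$ in the same way. Suppose that $K_X\cap K_Y=\emptyset$, and that the slices of $K_X$ and $K_Y$ at $t=0$ are at distance greater than $h$. Then for every $\eps>0$ there is a solution $u$ of \eqref{graph-eq} on $B_r\times[0,T]$ such that
\[
u\le\frac{\pi\eps T}{2\rho}\ \text{ on }X,\qquad
u\ge h-\frac{\pi\eps T}{2\rho}\ \text{ on }Y,\qquad
W\le2\sqrt{1+\eps^2}\ \text{ on }B_{r/2}\times[0,T].
\]
\end{lemma}

\begin{proof}
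The sets $K_X$ and $K_Y$ are compact. Mollifying $\min\{\dist(\cdot,(K_X)_0),h+2s\}-s$ for a small $s>0$, we get a smooth $g_0$ with $|Dg_0|\le1$ that is negative on $(K_X)_0$ and greater than $h$ on $(K_Y)_0$. By compactness, $g_0+t\,Qg_0$ satisfies the same two strict inequalities on $K_X$ and $K_Y$ for $t$ in some interval $[0,t_1]$, $t_1>0$. Since $K_X$ and $K_Y$ are disjoint, there is a smooth $g_1$ satisfying them on all of $K_X$ and $K_Y$. Set
\[
g=\zeta(t)(g_0+t\,Qg_0)+(1-\zeta(t))g_1,
\]
where $0\le\zeta\le1$ is smooth, equals $1$ near $0$, and vanishes for $t\ge t_1$. Let $u$ be given by Lemma~\ref{dirichlet}. Lemma~\ref{barrier}, applied to $u$ and to $h-u$, gives the first two inequalities.

For the third, let $\eta=r^2-|x|^2-2(n+1)t$ and $c=\eps r^{-2}(1+\eps^2)^{-1/2}$. By \eqref{evolution}, $\Box w\ge0\ge\Box\eta$. On the parabolic boundary $w\ge c\eta$, because $|Dg_0|\le1$ and $\eta\le0$ for $|x|=r$. By the maximum principle $w\ge c\eta$ everywhere, that is,
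\begin{equation}\label{conformal-lip}
\eta W\le r^2\sqrt{1+\eps^2}.
\end{equation}
On $B_{r/2}\times[0,T]$ we have $\eta\ge r^2/2$, and the bound on $W$ follows.
\end{proof}

Inequality \eqref{conformal-lip} is a Lipschitz bound for $u$ in the metric $\eta^{-2}|dx|^2$. Letting $\eps\to0$, we recover a form of Ilmanen's localized avoidance principle.

\begin{corollary}\label{avoidance}
If $X$ and $Y$ are disjoint in $B_R\times[0,T]$ and $32(n+1)T\le R^2$, then $d_{R/4}(t)\ge\frac12d_R(0)$ for all $t\in[0,T]$.
\end{corollary}

\begin{proof}
Let $0<h<d_R(0)$ and $r=R/2$. By compactness, $d_R(t)$ has a positive lower bound on $[0,T]$. So Lemma~\ref{separating} applies for some small $\rho>0$. For $x\in X_t\cap B_{R/4}$ and $y\in Y_t\cap B_{R/4}$ it gives
\[
h-\pi\eps T/\rho\le u(y,t)-u(x,t)\le2\sqrt{1+\eps^2}\,|x-y|.
\]
Let $\eps\to0$ and then $h\to d_R(0)$.
\end{proof}

\subsection{Curvature of the separating graph}
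The point of the next lemma is that the dependence on $\eps$ is only logarithmic.

\begin{lemma}\label{curvature}
Let $0<\eps\le1$, and let $u$ solve \eqref{graph-eq} on $B_r\times[0,T]$ with $W\le3$. Put $L=\log(12/\eps)$. Then
\[
W|A|\le C\big(T^{-1/2}+r^{-1}L^{1/2}\big)\qquad\text{on }B_{r/2}\times\{T\}.
\]
\end{lemma}

\begin{proof}
The function $\vphi=12/W$ is a constant multiple of $w$, so $\Box\vphi=|A|^2\vphi$. Also $4\le\vphi\le e^L$ and $L>1$. Define
\[
F=F(\vphi)=\vphi-2+L^{-1}\log\vphi.
\]
Since $0<\log\vphi\le L$, we have
\[
2\le\frac{\vphi}{2}\le F\le\vphi,\qquad 1\le F'\le\frac54,\qquad
\vphi F'-F\ge1,\qquad F''=-\frac1{L\vphi^2}.
\]
Therefore
\[
\Box F=\vphi F'|A|^2-F''|\nabla\vphi|^2\ge(F+1)|A|^2+L^{-1}|\nabla\log\vphi|^2,
\]
and so
\[
\Box\log F\ge|A|^2+\frac{|A|^2}{F}+\frac{|\nabla\log\vphi|^2}{LF}+|\nabla\log F|^2.
\]
Where $A\ne0$, equation \eqref{evolution} and the inequality $\big|\nabla|A|\big|\le|\nabla A|$ give
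\[
\Box\log|A|\le|A|^2+\big|\nabla\log|A|\big|^2.
\]
Let $G=|A|/F$. Subtracting the last two inequalities,
\[
\Box\log G\le-FG^2-\frac{|\nabla\log\vphi|^2}{LF}+|\nabla\log G|^2+2\langle\nabla\log G,\nabla\log F\rangle.
\]
As $|\nabla\log F|\le3|\nabla\log\vphi|$, the last term is at most
\[
9LF|\nabla\log G|^2+\frac{|\nabla\log\vphi|^2}{LF}.
\]
Using $LF\ge1$, we arrive at
\begin{equation}\label{key}
\Box\log G\le F\big(10L|\nabla\log G|^2-G^2\big).
\end{equation}
The large factor $F$ multiplies both terms of \eqref{key}, and this is what allows a cutoff.

Let $\xi=r^2-|x|^2$. Where $\xi>0$, equation \eqref{evolution} gives
\[
|\nabla\log\xi|^2\le4r^2\xi^{-2},\qquad \Box\log\xi\le(2n+6)r^2\xi^{-2}.
\]
The continuous function $\sqrt t\,\xi G$ vanishes on the parabolic boundary. If it is not identically zero, then at a maximum point we have $\nabla\log G=-\nabla\log\xi$ and $\Box\log(\sqrt t\,\xi G)\ge0$. At that point \eqref{key} yields
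\[
FG^2\le\frac1{2t}+\frac{(2n+6)r^2}{\xi^2}+\frac{40LFr^2}{\xi^2}.
\]
Multiply by $t\xi^2/F$ and use $F\ge1$. This shows that, everywhere in the cylinder,
\[
t\xi^2G^2\le\tfrac12r^4+(40L+2n+6)r^2T.
\]
On $B_{r/2}$ we have $\xi\ge\frac34r^2$. Since $W|A|=12|A|/\vphi\le12G$, the lemma follows by taking $t=T$.
\end{proof}

\subsection{The estimate}
For two curves $\alpha,\beta:[0,1]\to\R^{n+1}$, define their \emph{overlap} by
\[
\omega(\alpha,\beta)=\min_{|e|=1}\Big(\max_s e\cdot\alpha(s)-\min_s e\cdot\beta(s)\Big).
\]
It is positive exactly when no hyperplane separates the two curves.

\begin{theorem}[Main estimate]\label{main-est}
Suppose that $X$ and $Y$ are disjoint in $B_R\times[0,T]$, and that
\[
0<\ell\le\sqrt T\le\frac{R}{32\sqrt{n+1}}.
\]
Let $\alpha$ and $\beta$ be Lipschitz curves in $X_T\cap B_\ell$ and $Y_T\cap B_\ell$, and let $\Lambda$ be the sum of their lengths. Then $d=\min\{d_R(0),\sqrt T\}$ satisfies
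\[
\omega(\alpha,\beta)\,d\le C\ell^2\Lambda\left(\frac1{\sqrt T}+\frac1R\sqrt{\log\frac{2T}{d^2}}\right).
\]
\end{theorem}

We need one more lemma, which concerns a single time.

\begin{lemma}\label{ruled}
Let $u$ be smooth on $B_\ell$, and suppose that the graph of $u/\eps$ satisfies $W|A|\le\delta$. Let $\alpha,\beta$ be Lipschitz curves in $B_\ell$ of total length $\Lambda$. If $u\le a$ on $\alpha$ and $u\ge b$ on $\beta$, where $b-a>2\ell\eps$, then
\[
(b-a-2\ell\eps)\,\omega(\alpha,\beta)\le4\sqrt2\,\delta\ell^2\Lambda.
\]
\end{lemma}

\begin{proof}
Mollification approximates $\alpha$ and $\beta$ uniformly by smooth curves in $B_\ell$ that are no longer, and it changes $a$, $b$, $\omega$ arbitrarily little. So we may assume the curves are smooth.

Let $N=Du/W$. If $\tau\perp Du$, then $(\tau,0)$ is tangent to the graph. As $-N$ is the horizontal part of the unit normal,
\begin{equation}\label{turning}
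|\partial_\tau N|\le|A||\tau|\le\delta|\tau|/W.
\end{equation}
On the square $[0,1]^2$ define
\[
S(s,q)=(1-q)\alpha(s)+q\beta(s),\qquad U=u\circ S.
\]
By Sard's theorem, almost every $\lambda\in(a,b)$ is a regular value of $U$ and of its restrictions to the sides $s=0$ and $s=1$. For such $\lambda$, the set $\{U=\lambda\}$ is a compact one-manifold with boundary on those two sides, and it avoids the sides $q=0$ and $q=1$. Orient it by the vector field $(U_q,-U_s)$, and let $V(\lambda)$ be the total variation of $N\circ S$ along it.

We first bound the integral of $V$. The differential of $S$ sends $(U_q,-U_s)$ to
\[
\tau=(Du\cdot S_q)S_s-(Du\cdot S_s)S_q.
\]
This vector is orthogonal to $Du$, and $|\tau|\le|Du|\,|S_s\wedge S_q|$. By the coarea formula, \eqref{turning} and $|S_q|\le2\ell$,
\begin{equation}\label{coarea}
\int_a^bV(\lambda)\,d\lambda\le\int_{[0,1]^2}|\partial_\tau N|
\le\delta\int_{[0,1]^2}|S_s||S_q|\le\delta\ell\Lambda.
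\end{equation}

Next we bound $V(\lambda)$ from below. On the side $s=0$, the points of $\{U=\lambda\}$ with $U_q>0$ are initial points of arcs, and those with $U_q<0$ are terminal points. Since $U(0,0)<\lambda<U(0,1)$, there is one more of the first kind than of the second. So some arc starts on $s=0$ and ends on $s=1$. Let $x$ run over the image of this arc under $S$, starting from $x_0$, and put $N_0=N(x_0)$. Along the arc $N\cdot dx=0$, so $d(N\cdot x)=x\cdot dN$. Hence
\begin{equation}\label{almost-plane}
|N(x)-N_0|\le V(\lambda),\qquad |N(x)\cdot x-N_0\cdot x_0|\le\ell V(\lambda).
\end{equation}
Given $s_0\in[0,1]$, take the first point of the arc with $s=s_0$. The derivative of $s$ along the arc is nonnegative there, which means that $U_q=Du\cdot(\beta(s_0)-\alpha(s_0))\ge0$. The corresponding point $x$ lies on the segment from $\alpha(s_0)$ to $\beta(s_0)$, so
\[
N(x)\cdot\alpha(s_0)\le N(x)\cdot x\le N(x)\cdot\beta(s_0).
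\]
Combining this with \eqref{almost-plane}, we find that for every $s_0$,
\[
N_0\cdot\alpha(s_0)-2\ell V(\lambda)\le N_0\cdot x_0\le N_0\cdot\beta(s_0)+2\ell V(\lambda).
\]
Thus $|N_0|\,\omega(\alpha,\beta)\le4\ell V(\lambda)$.

The point $x_0$ lies on the segment from $\alpha(0)$ to $\beta(0)$. The values that $u$ takes at the points of this segment where $|Du|\le\eps$ form a set of measure at most $2\ell\eps$. For $\lambda$ outside that set we have $|N_0|\ge1/\sqrt2$, and so $\omega(\alpha,\beta)\le4\sqrt2\,\ell V(\lambda)$. Integrating over these $\lambda$ and using \eqref{coarea} finishes the proof.
\end{proof}

\begin{proof}[Proof of the main estimate]
Note that $d>0$ by compactness. We may assume $\omega(\alpha,\beta)>0$. Set
\[
r=\frac R8,\qquad\rho=\frac d5,\qquad h=\frac d2,\qquad\eps=\frac{d^2}{100T}\le\frac1{100}.
\]
Every point within distance $\rho$ of $B_r$ lies in $B_{R/4}$. By Corollary~\ref{avoidance}, $d_{R/4}(t)\ge d/2>2\rho$ on $[0,T]$, so the sets $K_X$ and $K_Y$ of Lemma~\ref{separating} are disjoint. Their initial slices are at distance at least $d-2\rho>h$. Since $\pi\eps T/(2\rho)=\pi d/40<d/8$, that lemma gives a solution $u$ with
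\[
u\le\frac d8\ \text{ on }X,\qquad u\ge\frac{3d}8\ \text{ on }Y,\qquad W\le3\ \text{ on }B_{R/16}\times[0,T].
\]
Apply Lemma~\ref{curvature} on $B_{R/16}$. Here $L=\log(1200T/d^2)\le C\log(2T/d^2)$, because $d^2\le T$. So at time $T$, on $B_{R/32}\supset B_\ell$,
\[
W|A|\le\delta:=C\left(\frac1{\sqrt T}+\frac1R\sqrt{\log\frac{2T}{d^2}}\right).
\]
Finally apply Lemma~\ref{ruled} to $u(\cdot,T)$ with $a=d/8$ and $b=3d/8$. Since $\ell$ and $d$ are at most $\sqrt T$, we have $2\ell\eps\le d/50$, and so $b-a-2\ell\eps\ge d/5$. We conclude that $\omega(\alpha,\beta)\,d\le20\sqrt2\,\delta\ell^2\Lambda$.
\end{proof}

\section{Proof of the theorems}
From now on, constants may depend on the two flows, but not on $t$.

\begin{proof}[Proof of Theorem~\ref{thm-weak}]
Suppose first that for every $t<0$ some hyperplane separates $X_t$ from $Y_t$. For each integer $k\ge1$, choose a unit vector $v_k$ and a number $c_k$ such that
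\[
X_t\subset\{x\cdot v_k\le c_k\},\qquad Y_t\subset\{x\cdot v_k\ge c_k\}
\]
at $t=-k$. By Lemma~\ref{halfspace-lemma}, these inclusions hold for all $t\ge-k$. Since $X_{-1}$ and $Y_{-1}$ are nonempty, the $c_k$ are bounded. A subsequence of $(v_k,c_k)$ converges, and the limiting hyperplane gives (i).

Otherwise there is a time $t_0$ at which no hyperplane separates the slices. Then for each unit vector $e$ there are $x\in X_{t_0}$ and $y\in Y_{t_0}$ with $e\cdot(x-y)>0$. By compactness of the sphere, finitely many pairs $(x_i,y_i)$ serve all $e$. Choose a Lipschitz curve $\alpha$ in $X_{t_0}$ through all the $x_i$, and a Lipschitz curve $\beta$ in $Y_{t_0}$ through all the $y_i$. Then $\omega(\alpha,\beta)>0$. Fix a ball $B_\ell$ containing both curves.

For $t$ sufficiently negative, Theorem~\ref{main-est} applies on the interval $[t,t_0]$, with $T=t_0-t\in[|t|/2,|t|]$ and $R=R(t)$. Let $d=\min\{d_{R(t)}(t),\sqrt T\}$. Either $d\le T^{-1/2}$, or $\log(2T/d^2)\le\log(2T^2)$ and the main estimate gives
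\[
d\le C\left(\frac1{\sqrt T}+\sqrt{\frac{\log(2T^2)}{|t|\log|t|}}\right).
\]
In both cases $d\le C|t|^{-1/2}$. For $|t|$ large this is less than $\sqrt T$, so $d=d_{R(t)}(t)$ and (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-smooth}]
By Lemma~\ref{examples-lemma}, the tracks of $M_t$ and $N_t$ satisfy the hypotheses of Theorem~\ref{thm-weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-slab}]
Let $D$ be the left side, and let $K$ be the closure of the convex set $\conv\bigcup M_t-\conv\bigcup N_t$. The right side is $\dist(0,K)$, which is clearly at most $D$.

For $|z|<D$, the flows $M_t-z$ and $N_t$ stay at distance at least $D-|z|$, so (ii) fails for them. By (i), there is a unit vector $e$ with $e\cdot(k-z)\le0$ for all $k\in K$. Thus the open ball $\{|z|<D\}$ contains no interior point of $K$. If $K$ has interior points, it is the closure of its interior, and so $\dist(0,K)\ge D$.

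If $K$ has no interior points, then all $M_t$ lie in one hyperplane and all $N_t$ lie in a parallel one. Being properly immersed hypersurfaces, they fill these hyperplanes, and the two sides are again equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-translator}]
Apply Theorem~\ref{thm-smooth} to the flows $\Sigma_i+te_{n+1}$. Alternative (ii) at $t=-h$ is the stated bound. In alternative (i) there are a unit vector $e$ and a number $c$ with
\[
e\cdot(x+te_{n+1})\le c\le e\cdot(y+te_{n+1})
\]
for all $x\in\Sigma_1$, $y\in\Sigma_2$ and $t<0$. Letting $t\to-\infty$ in both inequalities gives $e\cdot e_{n+1}=0$. So the hyperplane is parallel to $e_{n+1}$ and separates $\Sigma_1$ from $\Sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-static}]
For minimal hypersurfaces, apply Theorem~\ref{thm-smooth} to the static flows. If $R^2=|t|\log|t|$ is large, then $|t|^{-1/2}\le R^{-1}\sqrt{2\log R}$, which gives the bound.

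Now let $\Sigma_1,\Sigma_2$ be boundary components of a connected mean convex open set $\Omega$. Each $\Sigma_i$ divides $\R^{n+1}$ into two components~\cite{Sam69}. Let $Z_i$ be the closure of the one that does not contain $\Omega$. Then $Z_i\cap\overline\Omega=\Sigma_i$. The connected set $Z_1$ therefore avoids $\Sigma_2$, and it contains $\Sigma_1$, which lies outside $Z_2$. Hence $Z_1\cap Z_2=\emptyset$.

By Lemma~\ref{examples-lemma}, Theorem~\ref{thm-weak} applies to the static flows $Z_i\times(-\infty,0)$. A hyperplane separating $Z_1$ from $Z_2$ also separates $\Sigma_1$ from $\Sigma_2$. A segment in $B_R$ from $Z_1$ to $Z_2$ meets both $\Sigma_1$ and $\Sigma_2$, so the distance bound passes to the boundaries as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graph}]
Fix $0<s\le1$, and let $N_t=M_t+se_{n+1}$. Let $m(t)$ be the supremum in the statement, with $m(t)=0$ if the set is empty. We claim that when $R(t)\ge1$,
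\begin{equation}\label{graph-gap}
\dist(M_t\cap B_{R(t)},N_t)\ge\frac{s}{m(t)+1}.
\end{equation}
Suppose that $p=(x,f(x,t))\in B_{R(t)}$ and $p'=(y,f(y,t)+s)$ are closer than this. Follow the graph from $p$ over the segment from $x$ to $y$. While it remains in $B_{2R(t)}$, this path has length at most $(m(t)+1)|x-y|<1$. So it never leaves that ball, and $|f(y,t)-f(x,t)|\le m(t)|x-y|$. It follows that $s\le(m(t)+1)|p-p'|<s$, which is absurd.

By \eqref{graph-gap} and the hypothesis, alternative (ii) of Theorem~\ref{thm-smooth} fails. So a fixed hyperplane separates $M_t$ from $N_t$. It cannot be vertical, since the graphs are entire. Hence it is the graph of an affine function $P_s$ with
\[
f(\cdot,t)\le P_s\le f(\cdot,t)+s\qquad\text{for all }t<0.
\]
Letting $s\to0$, we see that $f$ is affine in $x$ and independent of $t$.
\end{proof}

\end{document}
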